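# Serre's partial Euler characteristics can be negative over regular local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Serre's conjecture on partial Euler characteristics, for every index $i\ge1$ and every residue characteristic $p>0$. In particular, the multiplicity of a proper intersection in a ramified regular local ring can exceed the length of the scheme-theoretic intersection by an arbitrarily large factor.

## 1. Introduction

Let $R$ be a regular local ring, and let $M,N$ be finitely generated modules with $\ell(M\otimes_RN)<\infty$. Put
$$\chi_i(M,N)=\sum_{j\ge i}(-1)^{j-i}\,\ell\big(\operatorname{Tor}^R_j(M,N)\big).$$
Then $\chi=\chi_0$ is Serre's intersection multiplicity, and $\chi_1=\ell(M\otimes N)-\chi$. Serre's conjecture on partial, or higher, Euler characteristics asserts that for $i\geq 1$:

- **(a)** $\chi_i(M,N)\ge0$;
- **(b)** $\chi_i(M,N)=0$ only if $\operatorname{Tor}^R_j(M,N)=0$ for all $j\ge i$.

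For $i=1$ and $\dim M+\dim N=\dim R$, this says that multiplicity is at most length, with equality only for Cohen–Macaulay modules.

**Previous results.** Serre [Se] proved nonnegativity for Koszul complexes and treated regular rings containing a field. For unramified regular rings, the conjecture was proved by Lichtenbaum [Li] for $i\ge2$ and by Hochster [Ho2] for $i=1$. Hayasaka and Hyry [HH] extended Serre's inequalities to generalized Koszul complexes. They deduced that the Buchsbaum–Rim multiplicity of a parameter module is at most its colength, with equality only over Cohen–Macaulay rings.

Over ramified regular rings, Serre's conjectures on $\chi_0$ are now theorems. Vanishing is due to Roberts [Ro] and Gillet–Soulé [GS], and nonnegativity to Gabber [Be]. Positivity was proved in 2026 by OpenAI [Op], with further proofs by Ma [Ma] and Lau [La]. To my knowledge, (a) and (b) remained open in the ramified case, and negative Euler characteristics were known only over singular rings [DHM, Du].

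**New results.** Fix any prime $p$. The rings $R$ below are ramified regular local rings of the form $\mathbb Z_p[[x_1,\dots,x_d]]/(p-g)$. We say that ideals $I,J$ *meet properly* if $I+J$ is primary to the maximal ideal and $\dim R/I+\dim R/J=\dim R$.

**Theorem A.** *For every $\varepsilon>0$ there are such a ring $R$ and $R$-modules $M,N$ of finite length, killed by $p$, with*
$$\ell\big(\operatorname{Tor}_1^R(M,N)\big)<\varepsilon\,\ell(M\otimes_RN).$$

Here $\chi(M,N)=0$, so $\chi_2(M,N)<0$ when $\varepsilon\le1$.

**Theorem B.** *For every $\varepsilon>0$ there are such a ring $R$ and ideals $I,J$ meeting properly, with $I$ prime, such that*
$$\ell\big(R/(I+J)\big)<\varepsilon\,\chi(R/I,R/J).$$

**Theorem C.**

1. *There are such rings $R$, of arbitrarily large dimension $d$, over which both (a) and (b) fail for every $1\le i\le d-1$.*
2. *For every $i\ge1$ there are such a ring $R$ and ideals $I,J$ meeting properly with $\chi_i(R/I,R/J)<0$. If $i\ge3$, both ideals can be taken prime.*

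The range in C(1) is the largest possible, since the conjecture is trivial for $i\ge d$. Our examples have very large dimension. We do not decide whether $\chi_1$ or $\chi_2$ can be negative for two prime ideals.

**Method.** The proof has three steps.

- In §2 we find multigraded modules over a polynomial ring over $\mathbb Z_p$ that have $\operatorname{Tor}_0\ne0$ and $\operatorname{Tor}_1=0$ in one degree.
- In §3 we pass to a singular toric ring over which that degree accounts for almost all of $\operatorname{Tor}_0$ and $\operatorname{Tor}_1$. We also rescale, so that any fixed nonzero function on the special fibre acts almost bijectively.
- In §4 we project the toric ring birationally to a hypersurface $g=0$, and replace this hypersurface by the regular one $g=p$. The errors in both operations are controlled by one fixed function.

Section 2 uses the classical coordinatization argument of projective geometry. The arithmetic failure of lifting behind it is in the spirit of [Ho1]. The rescaling is a toric version of the Frobenius limits of Hilbert–Kunz theory. Section 4 adapts the familiar argument that partial derivatives of $g$ act null-homotopically on matrix factorizations of $g$.

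**Conventions.** For a finite abelian $p$-group $X$ we put $\ell(X)=\log_p|X|$. This is the length over any local ring with residue field $\mathbb F_p$. For a ring $\Lambda$, a finitely generated submodule $K\subseteq\Lambda^b$, and a $\Lambda$-module $N$ that is a finite $p$-group, we have
$$\ell\operatorname{Tor}_1^\Lambda(\Lambda^b/K,N)=\ell(K\otimes N)+\ell\big((\Lambda^b/K)\otimes N\big)-b\,\ell(N).\tag{1}$$

## 2. A rigid graded module

Let $E=\mathbb F_p^3$, and let $\lambda_1,\dots,\lambda_r$ be its one-dimensional subspaces, so $r=p^2+p+1$. Grade $P=\mathbb Z_p[z_1,\dots,z_r]$ by $\mathbb Z^r$, with $\deg z_s=\mathbf e_s$.

For $S\subseteq\{1,\dots,r\}$ put $E_S=\sum_{s\in S}\lambda_s$ and $\mathbf e_S=\sum_{s\in S}\mathbf e_s$. Define a graded $P$-module $U$ by $U_{\mathbf e_S}=E/E_S$, all other components being zero. For $s\notin S$, the variable $z_s$ acts by the natural surjection $E/E_S\to E/E_{S\cup\{s\}}$.

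**Lemma 1.** *Every extension $0\to U\to\tilde U\to U\to0$ of graded $P$-modules splits.*

*Proof.* The multiplication map $\tilde U_0\to\tilde U_{\mathbf e_S}$ is onto, and its kernel $G_S$ is an extension of $E_S$ by $E_S$. It suffices to find an additive section $\sigma:E\to\tilde U_0$ with $\sigma(\lambda_s)\subseteq G_{\{s\}}$ for all $s$. Such a section induces compatible sections in all degrees.

The subgroup $\sum_{s\in S}G_{\{s\}}$ of $G_S$ contains the subgroup $E_S$ and maps onto the quotient $E_S$. So it equals $G_S$. Since $|G_S|=|E_S|^2$, the group $G_S$ depends only on the subspace $F=E_S$. Call it $G(F)$. We have $G(F+F')=G(F)+G(F')$, and comparing orders gives
$$G(F\cap F')=G(F)\cap G(F').$$
We write $G(u,u',\dots)$ for $G$ of the span of the vectors listed.

Write $E=\mathbb F_pe\oplus H$ with $\dim H=2$, and choose a lift $\tilde e\in G(e)$ of $e$. For $0\ne u\in H$ we have $G(e,u)=G(u)\oplus G(e+u)$. So there is a unique $\sigma(u)\in G(u)$ with $\tilde e+\sigma(u)\in G(e+u)$, and it lifts $u$. Put $\sigma(0)=0$.

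If $u,u'\in H$ are independent, then
$$\tilde e+\sigma(u)+\sigma(u')\in G(e+u,u')\cap G(e+u',u)=G(e+u+u').$$
Consequently $\sigma(u)+\sigma(u')\in G(u,u')\cap G(e,u+u')=G(u+u')$. Hence $\sigma(u+u')=\sigma(u)+\sigma(u')$.

If $u,u'$ are nonzero and dependent, choose $u''\in H$ outside their span. Then
$$\sigma(u+u')+\sigma(u'')=\sigma(u+u'+u'')=\sigma(u)+\sigma(u'+u'')=\sigma(u)+\sigma(u')+\sigma(u'').$$
So $\sigma$ is additive on $H$.

In particular, for $0\neq u\in H$ we get $p\tilde e=p(\tilde e+\sigma(u))\in G(e)\cap G(e+u)=0$. We may therefore extend $\sigma$ additively by $\sigma(e)=\tilde e$. Every $\lambda_s$ is spanned by a vector $u$ or $e+u$ with $u\in H$, so $\sigma$ is the required section. ∎

This is where mixed characteristic is essential. With $\mathbb F_p[[t]]$ in place of $\mathbb Z_p$, the extension $U\otimes\mathbb F_p[t]/(t^2)$ would not split.

Let $V=\operatorname{Hom}(U,\mathbb Q_p/\mathbb Z_p)$ with the dual grading, and put
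$$\tau_i(a)=\ell\big(\operatorname{Tor}_i^P(U,V)_a\big),\qquad a\in\mathbb Z^r.$$
Each $\tau_i$ has finite support. The group $\operatorname{Tor}_i^P(U,V)_0$ is Pontryagin dual to $\operatorname{Ext}^i(U,U)$, computed in the category of graded modules. Thus
$$\tau_0(0)\ge1,\qquad\tau_1(0)=0.\tag{2}$$

## 3. Isolating one degree

For $n\ge2$ let
$$B=P[v_{sj},w_{sj}:1\le s\le r,\ 1\le j\le n],\qquad \deg v_{sj}=\mathbf e_s,\quad\deg w_{sj}=-\mathbf e_s,$$
and let $A=B_0$. The ring $A$ is a tensor product of $r$ Segre rings, generated by the monomials $z_sw_{sj}$ and $v_{sj'}w_{sj}$. We put
$$k=\dim A/pA=2nr.$$

Let $\widehat A$ be the completion of $A$ at the ideal generated by $p$ and these monomials. It consists of the power series in degree-zero monomials, so $\widehat A$ and $\widehat A/p\widehat A$ are domains. It is not regular, since $rn(n+1)>2nr$. The same statements hold for the tensor powers $A^{\otimes t}$ over $\mathbb Z_p$, which are obtained by replacing $r$ with $rt$.

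**Proposition 2.** *Let $\varepsilon>0$. For some $n$, which may be taken arbitrarily large, there are integers $b,\mu$ and a constant $\gamma>0$ with the following property. For each $q\ge1$ there are a submodule $K_q\subseteq\widehat A^{\,b}$ of finite colength and an $\widehat A/p\widehat A$-module $N_q$ of finite length such that:*

1. *$K_q$ contains $p\widehat A^{\,b}$ and is generated by $\mu$ elements.*
2. *$\ell\big((\widehat A^{\,b}/K_q)\otimes N_q\big)\ge\gamma q^k$ and $\ell\operatorname{Tor}_1^{\widehat A}(\widehat A^{\,b}/K_q,N_q)\le\varepsilon\gamma q^k$.*
3. *As $q\to\infty$, we have $\ell(N_q)=O(q^k)$. For every fixed $t\ge1$ and every fixed nonzero $c$ in the completion of $A^{\otimes t}/pA^{\otimes t}$,*
$$\ell\big(N_q^{\otimes t}/cN_q^{\otimes t}\big)=O(q^{kt-1}).$$

We first compare Tor over $A$ with Tor over $B$. Put $\mathfrak v_s=(z_s,v_{s1},\dots,v_{sn})$ and $\mathfrak w_s=(w_{s1},\dots,w_{sn})$. For $a\in\mathbb Z^r$ write $\|a\|=\max_s|a_s|$.

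**Lemma 3.** *Let $\mathcal M,\mathcal Y$ be graded $B$-modules, and let $\rho\ge2$ be an integer. Assume the following.*

- *The groups $\operatorname{Tor}_j^B(B/\mathfrak v_s,\mathcal Y)_a$ and $\operatorname{Tor}_j^B(B/\mathfrak w_s,\mathcal Y)_a$ have length at most $\eta$, for all $s$, all $j\le2$ and all $\|a\|\le\rho$.*
- *$\mathcal M$ has a graded free resolution whose terms in homological degrees $0,1,2$ have $\beta$ summands $B(a)$ in total, all with $\|a\|\le\rho$.*

*Then, for $i=0,1$, there is a map*
$$\operatorname{Tor}_i^A(\mathcal M_0,\mathcal Y_0)\to\operatorname{Tor}_i^B(\mathcal M,\mathcal Y)_0$$
*whose kernel and cokernel have length at most $\beta(n+1)^{3r\rho+6}\eta$.*

*Proof.* Choose an $A$-free resolution $F$ of $\mathcal Y_0$ and a graded $B$-free resolution $G$ of $\mathcal Y$. Lift $B\otimes_A\mathcal Y_0\to\mathcal Y$ to a chain map $B\otimes_AF\to G$, and let $C$ be its cone. For a graded $B$-module $\mathcal X$ put
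$$\delta_j(\mathcal X)=\ell\big(H_j(\mathcal X\otimes_BC)_0\big).$$
The complex $(\mathcal X\otimes_BC)_0$ is the cone of $\mathcal X_0\otimes_AF\to(\mathcal X\otimes_BG)_0$. So it suffices to bound $\delta_j(\mathcal M)$ for $j\le2$. This description also shows:

- $\delta_j(B)=0$ for all $j$;
- $\delta_j(\mathcal X)=0$ for $j<0$;
- $\delta_j(\mathcal X)=\ell(\operatorname{Tor}_j^B(\mathcal X,\mathcal Y)_0)$ if $\mathcal X_0=0$.

Since $C$ consists of free modules, short exact sequences in $\mathcal X$ give long exact homology sequences. For any graded resolution $L_\bullet\to\mathcal X$ we therefore have
$$\delta_j(\mathcal X)\le\sum_{i\ge0}\delta_{j-i}(L_i),\qquad \delta_j(L_0)\le\delta_j(\mathcal X)+\sum_{i\ge1}\delta_{j-i+1}(L_i).\tag{3}$$

Put $m=n+1$ and $D_j=\max_{\|a\|\le\rho}\delta_j(B(a))$. Let $j\le2$ and $0<\|a\|\le\rho$, and choose $s$ with $a_s\ne0$.

If $a_s>0$, then $\mathcal X=(B/\mathfrak v_s)(a)$ has $\mathcal X_0=0$. The $i$-th term of its Koszul resolution is a sum of at most $m^i$ copies of $B(a-i\mathbf e_s)$. Moreover $\|a-i\mathbf e_s\|\le\rho$ for $i\le3$. The second inequality in (3) gives
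$$\delta_j(B(a))\le\eta+m\,\delta_j(B(a-\mathbf e_s))+m^2D_{j-1}+m^3D_{j-2}.$$
If $a_s<0$, we use $\mathfrak w_s$ and get the same inequality with $a+\mathbf e_s$ in place of $a-\mathbf e_s$.

We reach $a=0$ in at most $r\rho$ steps. Hence
$$D_j\le m^{r\rho}\big(\eta+m^2D_{j-1}+m^3D_{j-2}\big).$$
As $m\ge3$, this gives $D_0\le m^{r\rho}\eta$, then $D_1\le m^{2r\rho+3}\eta$, then $D_2\le m^{3r\rho+6}\eta$. Now apply the first inequality in (3) to $\mathcal M$. ∎

*Proof of Proposition 2.* Let $h$ be a large integer, and put
$$n=h^8,\qquad\kappa=h^6.$$
In Steps 1–3, the implied constants depend only on $p$. In particular, they are independent of $h$ and $q$.

**Step 1: the modules.** Base change $U$ and $V$ along the flat map $P\to P$, $z_s\mapsto z_s^{2\kappa}$, multiplying the original degrees by $2\kappa$. Call the first result $U'$. Twist the second by $\kappa\mathbf 1=(\kappa,\dots,\kappa)$ and call it $V'$. By flatness,
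$$\ell\big(\operatorname{Tor}_i^P(U',V')_a\big)=\tau_i\Big(\Big\lfloor\frac{a+\kappa\mathbf 1}{2\kappa}\Big\rfloor\Big),\tag{4}$$
where the floor is taken coordinatewise.

Write $(v^h)$ for the ideal generated by all the $v_{sj}^h$, and similarly $(w^h)$. Define graded $B$-modules
$$\mathcal M=U'\otimes_{\mathbb Z_p}\mathbb Z_p[v,w]/(v^h),\qquad \mathcal N=V'\otimes_{\mathbb Z_p}\mathbb Z_p[v,w]/(w^h).$$
Resolve $\mathcal M$ by the tensor product of the Koszul complex on the $v_{sj}^h$ with the base change of a fixed graded resolution of $U$ by free modules of finite rank. This gives
$$\operatorname{Tor}_i^B(\mathcal M,\mathcal N)=\operatorname{Tor}_i^P(U',V')\otimes_{\mathbb Z_p}\mathbb Z_p[v,w]/(v^h,w^h).\tag{5}$$
This resolution satisfies the hypothesis of Lemma 3 with $\beta=O(n^2)$ and $\rho=O(\kappa)$. In particular $\rho\le n$ for large $h$.

Let $B^{(q)}=\mathbb Z_p[z^{1/q},v^{1/q},w^{1/q}]$, graded by $\frac1q\mathbb Z^r$, and let $A^{(q)}\supseteq A$ be its degree-zero part. Put
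$$N_q=(B^{(q)}\otimes_B\mathcal N)_0.$$
This is an $A^{(q)}$-module. As an $A$-module it equals $\mathcal Y_0$, where
$$\mathcal Y=\bigoplus_\theta\mathcal N(-\deg\theta)$$
and $\theta$ runs over the monomials of $B^{(q)}$ with all exponents in $[0,1)$ and degree in $\mathbb Z^r$. There are $q^k$ such monomials, since the exponents of $v$ and $w$ determine those of $z$. Each satisfies $\|\deg\theta\|\le n$.

**Step 2: Tor over $B$.** We have
$$\operatorname{Tor}_i^B(\mathcal M,\mathcal Y)_0=\big(B^{(q)}\otimes_B\operatorname{Tor}_i^B(\mathcal M,\mathcal N)\big)_0.$$
Using (5), decompose this group according to the monomials in $v^{1/q},w^{1/q}$ with exponents in $[0,h)$. There are $(qh)^k$ of these. Choose one uniformly at random, and let $-\xi$ be its degree. By (4),
$$\ell\big(\operatorname{Tor}_i^B(\mathcal M,\mathcal Y)_0\big)=(qh)^k\ \mathbb E\,\tau_i\Big(\Big\lfloor\frac{\xi+\kappa\mathbf 1}{2\kappa}\Big\rfloor\Big).$$

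Each coordinate $\xi_s$ is a sum of $n$ exponents minus a sum of $n$ others. These exponents are independent and identically distributed in $[0,h)$. So $\xi_s$ has mean zero and variance at most $nh^2$. By Chebyshev's inequality, the argument of $\tau_i$ is nonzero with probability at most $rnh^2/\kappa^2=r/h^2$. By (2),
$$\ell\big(\operatorname{Tor}_0^B(\mathcal M,\mathcal Y)_0\big)\ge(1-rh^{-2})(qh)^k,\qquad \ell\big(\operatorname{Tor}_1^B(\mathcal M,\mathcal Y)_0\big)=O(h^{-2})(qh)^k.\tag{6}$$

**Step 3: Tor over $A$.** Let
$$\Gamma=\mathbb F_p[v_1,\dots,v_n,w_1,\dots,w_n]/(w^h),\qquad \deg v_j=1,\quad\deg w_j=-1.$$
Then $\mathcal N=V'\otimes_{\mathbb F_p}\Gamma^{\otimes r}$. In every degree of absolute value at most $4n$, we have three bounds.

- The dimension of $\Gamma$ is at most $h^n\binom{nh+5n}{n}\le2^{O(n)}h^{2n}$. Indeed, there are $h^n$ monomials in $w$, and the degree in $v$ is at most $nh+4n$.
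- The Koszul homology of $\Gamma$ on $v_1,\dots,v_n$ is $\mathbb F_p[w]/(w^h)$, so its dimension is at most $h^n$.
- The $j$-th Koszul homology of $\Gamma$ on $w_1,\dots,w_n$ is free over $\mathbb F_p[v]$ on $\binom nj$ generators of degree $-jh$. For $j\le2$ its dimension is therefore at most $2^{O(n)}$.

The module $V'$ and its Koszul homology on $z_s$ have total dimension $O(\kappa^r)$. For large $h$ they lie in degrees of norm at most $n$.

Now apply the Künneth formula. Use the second or third bound for the $s$-th copy of $\Gamma$, and the first bound for the other $r-1$ copies. For $j\le2$ and $\|a\|\le2n$, it follows that both $\operatorname{Tor}_j^B(B/\mathfrak v_s,\mathcal N)_a$ and $\operatorname{Tor}_j^B(B/\mathfrak w_s,\mathcal N)_a$ have length at most
$$2^{O(n)}\,h^n\,h^{2n(r-1)}=2^{O(n)}h^{k-n}.$$

So Lemma 3 applies to $\mathcal Y$ with $\eta=q^k2^{O(n)}h^{k-n}$. Since $\rho\log(n+1)=O(h^6\log h)=O(n)$, the error bound in that lemma is at most
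$$2^{O(n)}h^{-n}(qh)^k.$$
The factor $2^{O(n)}h^{-n}$ tends to zero as $h\to\infty$.

Put $\gamma=h^k/2$. By (6), we can fix an arbitrarily large $h$ such that, for all $q$,
$$\ell(\mathcal M_0\otimes_AN_q)\ge\gamma q^k,\qquad\ell\operatorname{Tor}_1^A(\mathcal M_0,N_q)\le\varepsilon\gamma q^k.\tag{7}$$
From now on, constants may depend on $h$.

**Step 4: rescaling.** The module $\mathcal M_0$ is a finite group killed by $p$. Nonconstant monomials of $A$ act nilpotently on it, because each involves a variable $z$ or $v$. Write $\mathcal M_0=A^b/K$, with $K$ generated by $\mu$ elements. Let $K_q\subseteq(A^{(q)})^b$ be the submodule generated by $K$.

Then $(A^{(q)})^b/K_q=A^{(q)}\otimes_A\mathcal M_0$, and $K_q$ is a quotient of $A^{(q)}\otimes_AK$. By (1), the inequalities (7) remain true for the pair $\big((A^{(q)})^b/K_q,\,N_q\big)$ over $A^{(q)}$. Both of these modules are finite groups killed by $p$, and nonconstant monomials act nilpotently on them.

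Identify $A^{(q)}$ with $A$ by multiplying all exponents by $q$, and then complete. This proves (1) and (2) of the proposition.

**Step 5: property (3).** The module $\mathcal N$ has a finite graded filtration whose factors are twists of $B/(p,z,w)$. After the identification in Step 4, $N_q$ therefore has a filtration with factors
$$\big(\mathbb F_p[z,v,w]/(z^q,w^q)\big)_{qa},$$
where $a$ runs through a finite list independent of $q$. The same holds for $N_q^{\otimes t}$, with $rt$ in place of $r$. The function $X\mapsto\ell(X/cX)$ is subadditive on short exact sequences. So it suffices to treat one factor $X$ of $N_q^{\otimes t}$.

The module $X$ has a basis of monomials, all of whose exponents are $O(q)$. The exponents of the variables $v_{sn}$ are determined by the other $kt$ exponents. Hence $\ell(X)=O(q^{kt})$.

Order monomials by total degree and then lexicographically, and let $y_0$ be the least monomial occurring in $c$. As $y$ runs over the basis monomials with $y_0y\ne0$ in $X$, the elements $cy$ have distinct least terms. So they are linearly independent.

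Thus $\ell(X/cX)$ is at most the number of basis monomials killed by $y_0$. In such a monomial, some exponent of $z$ or $w$ lies within a fixed distance of $q$. There are $O(q^{kt-1})$ such monomials. ∎

## 4. Transfer to a regular ring

For modules $X,Y$ over a ring containing an element $c$, write $X\preceq_cY$ if multiplication by $c$ on $X$ factors through $Y$. This relation is preserved by tensoring with any module. Also, $X\preceq_cY\preceq_{c'}Z$ implies $X\preceq_{cc'}Z$. For modules of finite length,
$$X\preceq_cY\quad\Longrightarrow\quad\ell(X)\le\ell(Y)+\ell(X/cX).\tag{8}$$

We use the Cohen–Gabber theorem [GO] in the following form. A complete Noetherian local domain of characteristic $p$ with residue field $\mathbb F_p$ is finite over a power series subring $\mathbb F_p[[x_1,\dots,x_e]]$, with separable extension of fraction fields.

**Proposition 4.** *Let $\Lambda$ be a complete Noetherian local domain of characteristic zero and dimension $d\ge2$, with residue field $\mathbb F_p$. Assume that $\Lambda$ is not regular and that $\bar\Lambda=\Lambda/p\Lambda$ is a domain.*

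*Then there are a ramified regular local ring $R=\mathbb Z_p[[x_1,\dots,x_d]]/(p-g)$, a finite homomorphism $R\to\bar\Lambda$, and an element $c\in R$ with nonzero image in $\bar\Lambda$, with the following property.*

*Let $K\subseteq\Lambda^b$ contain $p\Lambda^b$ and be generated by $\mu$ elements. Then there is a submodule $L\subseteq R^b$ such that:*

1. *$L$ contains $pR^b$ and is generated by $\mu+(d+2)b$ elements. It has finite colength if $K$ does.*
2. *$L\otimes_RN\preceq_cK\otimes_\Lambda N$ as $R$-modules, for every $\bar\Lambda$-module $N$.*
3. *For every such $N$, there is a surjection $(R^b/L)\otimes_RN\to(\Lambda^b/K)\otimes_\Lambda N$ whose kernel is killed by $c$.*

*Proof.* **The ring.** Choose $\bar x_1,\dots,\bar x_{d-1}\in\bar\Lambda$ by the Cohen–Gabber theorem. Choose a primitive element $\bar x_d$ of the resulting field extension, lying in the maximal ideal of $\bar\Lambda$, and let $\nu$ be its degree. Lift these elements to $x_1,\dots,x_d\in\Lambda$.

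Then $\Lambda$ is a finite extension of $Q_0=\mathbb Z_p[[x_1,\dots,x_{d-1}]]$. After localizing $Q_0$ at $(p)$, the module $\Lambda$ becomes free over a discrete valuation ring. By Nakayama's lemma, $1,x_d,\dots,x_d^{\nu-1}$ is a basis. This has two consequences.

- The minimal polynomial $g$ of $x_d$, which has coefficients in the normal ring $Q_0$, reduces modulo $p$ to the minimal polynomial of $\bar x_d$.
- There is $c_0\in Q_0\setminus pQ_0$ with $c_0\Lambda\subseteq T$, where $T=Q_0[x_d]\subseteq\Lambda$.

Let $Q=\mathbb Z_p[[x_1,\dots,x_d]]$ be the power series ring in $d$ variables. By Weierstrass division, $T=Q/(g)$. If $T$ were regular, it would be normal and hence equal to $\Lambda$. So $T$ is not regular, and $g\in\mathfrak m_Q^2$. Therefore
$$R=Q/(p-g)$$
is regular of dimension $d$, and $0\ne p\in\mathfrak m_R^2$. The map to $\bar\Lambda$ is $R\to Q/(p,g)=T/pT\to\bar\Lambda$.

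Let $\partial=\partial/\partial x_d$ and $c_1=\partial g$. By separability, $c_1$ has nonzero image in $\bar\Lambda$. Put $c=c_0^3c_1^2$.

**The submodule.** Let $u_1,\dots,u_\mu$ generate $K$. Let $W\subseteq Q^b$ be generated by $(p,g)Q^b$ and by lifts of the elements $c_0u_j\in T^b$. If $K$ has finite colength, add to $W$ the submodules $x_i^aQ^b$ for $1\le i\le d$, where $a$ is so large that $x_i^a\Lambda^b\subseteq K$. Put
$$L=W/(g-p)Q^b\subseteq R^b,\qquad K'=W/gQ^b\subseteq T^b.$$

Property (1) is clear. We have
$$c_0^2K\subseteq K'\subseteq K,\tag{9}$$
because $c_0^2\sum a_ju_j=\sum(c_0a_j)(c_0u_j)$ for $a_j\in\Lambda$. The two modules in (3) are the quotients of $N^b$ by the images of $K'\otimes_TN$ and of $K\otimes_\Lambda N$. So (9) gives (3).

**Comparison of $L$ and $K'$.** For $f\in\{g,g-p\}$ put
$$W_f=W/\big(fQ^b+(p,g)W\big).$$
Then $W_g=K'/pK'$ and $W_{g-p}=L/pL$. For both choices of $f$ we have $\partial f=c_1$. Let $\partial$ act on $Q^b$ coordinatewise, and define
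$$\pi_f:W\to W/(p,g)W,\qquad\pi_f(y)=c_1y-f\,\partial y.$$
This makes sense because $fQ^b\subseteq W$.

The map $\pi_f$ is $Q$-linear, since $\pi_f(ay)-a\pi_f(y)$ is represented by $-f(\partial a)y\in fW$. It kills $fQ^b$, since for $y\in Q^b$ the element $\pi_f(fy)$ is represented by $-f(f\partial y)\in fW$. So $\pi_{g-p}$ and $\pi_g$ induce $Q$-linear maps
$$W_{g-p}\longrightarrow W_g\longrightarrow W_{g-p}.$$

To compute the composite, take $y\in W$ and put $y'=c_1y-(g-p)\partial y$. Then
$$\partial y'=(\partial c_1)y-(g-p)\partial^2y\in W.$$
Hence $\pi_g(y')=c_1y'$, which equals $c_1^2y$ in $W_{g-p}$. Thus $L/pL\preceq_{c_1^2}K'/pK'$.

**Proof of (2).** Since $N$ is killed by $p$ and $g$, we obtain
$$L\otimes_RN\ \preceq_{c_1^2}\ K'\otimes_TN\ \preceq_{c_0^2}\ K\otimes_TN\ \preceq_{c_0}\ K\otimes_\Lambda N.$$
The second relation follows from (9). For the third, the inclusion $c_0\Lambda\subseteq T$ shows that $y\otimes y'\mapsto c_0y\otimes y'$ is a well-defined map $K\otimes_\Lambda N\to K\otimes_TN$. ∎

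## 5. Proofs of the theorems

### Proof of Theorem A

Apply Proposition 2 with $\varepsilon/2$, and then Proposition 4 with $\Lambda=\widehat A$. The ring $R$ and the element $c$ do not depend on $q$. Let $L_q\subseteq R^b$ correspond to $K_q$, and put $M_q=R^b/L_q$. Both $M_q$ and $N_q$ have finite length and are killed by $p$.

The number of generators of $L_q$ is bounded, and $\ell(N_q/cN_q)=O(q^{k-1})$. So Proposition 4 and (8) give
$$\ell(L_q\otimes_RN_q)\le\ell(K_q\otimes_\Lambda N_q)+O(q^{k-1}),$$
$$0\le\ell(M_q\otimes_RN_q)-\ell\big((\Lambda^b/K_q)\otimes_\Lambda N_q\big)\le O(q^{k-1}).$$
Apply (1) over $R$ and over $\Lambda$. We get
$$\ell\operatorname{Tor}_1^R(M_q,N_q)\le\tfrac\varepsilon2\gamma q^k+O(q^{k-1}),\qquad\ell(M_q\otimes_RN_q)\ge\gamma q^k.$$
Taking $q$ large proves the theorem. The dimension $d=2nr+1$ can be made arbitrarily large. ∎

### From modules to ideals

**Lemma 5.** *Let $R$ be a complete regular local ring with residue field $\mathbb F_p$. Let $X,Y$ be nonzero finitely generated modules with $\ell(X\otimes Y)<\infty$ and $\dim X+\dim Y=\dim R$. For each $a\ge1$ there are a power series ring $R'$ over $R$ and ideals $I,J\subseteq R'$ meeting properly such that, as $a\to\infty$,*
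$$\ell\operatorname{Tor}_j^{R'}(R'/I,R'/J)=a^2\,\ell\operatorname{Tor}_j^R(X,Y)+O(a).$$
*These Tor modules vanish for $j>\dim R$. If $X$ is a torsion-free module over $R/\mathfrak p$ for a nonmaximal prime $\mathfrak p$, then $I$ can be taken prime. The same holds for $Y$ and $J$.*

*Proof.* Put $S=R/\operatorname{ann}X$. Make $\mathcal A=S\oplus X^a$ into a local $R$-algebra by declaring $X^a$ to have square zero.

If $X$ is torsion-free over $S=R/\mathfrak p$, we use a different multiplication. The field $F=\operatorname{Frac}S$ has a discrete valuation, so it has finite extensions of every degree. Identify $F\oplus(F\otimes X^a)$ with such an extension, the first summand being the base field. Choose $0\ne u\in\mathfrak m_S$ with $u\cdot X^a\cdot X^a\subseteq S\oplus X^a$. Then $\mathcal A=S\oplus uX^a$ is a subring. It is a local domain with residue field $\mathbb F_p$, and it is isomorphic to $S\oplus X^a$ as an $R$-module.

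Construct $\mathcal A'$ from $Y$ in the same way. Write $\mathcal A=R[[y]]/I_0$ and $\mathcal A'=R[[y']]/J_0$, for disjoint finite sets of variables $y,y'$. Put $R'=R[[y,y']]$, $I=I_0R'$ and $J=J_0R'$. Then $R'/I=\mathcal A[[y']]$ and $R'/J=\mathcal A'[[y]]$, so the ideals meet properly.

An $R[[y]]$-free resolution of $\mathcal A$ is an $R$-flat resolution, and $\mathcal A'[[y]]=R[[y]]\otimes_R\mathcal A'$. Hence
$$\operatorname{Tor}_j^{R'}(R'/I,R'/J)\cong\operatorname{Tor}_j^R(\mathcal A,\mathcal A').$$
Expanding the direct sums proves the lemma. ∎

### Proof of Theorem B

Apply Proposition 2 with $1/2$ in place of $\varepsilon$. By (1),
$$\ell(K_q\otimes N_q)\le b\,\ell(N_q)-\tfrac12\gamma q^k.$$
Also $\gamma q^k\le b\,\ell(N_q)=O(q^k)$. So there is $0<\omega<1$, independent of $q$, with
$$\ell(K_q\otimes N_q)\le\omega\,b\,\ell(N_q).$$

Choose $t$ with $\omega^t<\varepsilon$. Apply Proposition 4 to the completion $\Lambda$ of $A^{\otimes t}$. Let $K_q^{(j)}\subseteq\Lambda^b$ be the flat base change of $K_q$ from the $j$-th tensor factor, and let $L_q^{(j)}\subseteq R^b$ be the corresponding submodule. Put
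$$X_q=L_q^{(1)}\otimes_R\cdots\otimes_RL_q^{(t)},\qquad Y_q=N_q^{\otimes t}.$$
Applying Proposition 4(2) to one factor at a time gives
$$X_q\otimes_RY_q\ \preceq_{c^t}\ K_q^{(1)}\otimes_\Lambda\cdots\otimes_\Lambda K_q^{(t)}\otimes_\Lambda Y_q\ \cong\ (K_q\otimes_{\widehat A}N_q)^{\otimes t}.$$
The number of generators of $X_q$ is bounded. By (8) and Proposition 2(3),
$$\ell(X_q\otimes_RY_q)\le\omega^t\big(b\,\ell(N_q)\big)^t+O(q^{kt-1}).$$

Each $L_q^{(j)}$ contains $pR^b$, so $X_q$ has rank $b^t$. Since $Y_q$ has finite length, a finite free resolution of $X_q$ shows that
$$\chi(X_q,Y_q)=b^t\ell(Y_q)=\big(b\,\ell(N_q)\big)^t\ge\gamma^tq^{kt}.$$
For large $q$ we conclude that $\ell(X_q\otimes Y_q)<\varepsilon\,\chi(X_q,Y_q)$.

Dividing $X_q$ by its torsion submodule preserves the right side and does not increase the left side. Now apply Lemma 5 with $\mathfrak p=0$ and $a$ large. ∎

### Proof of Theorem C

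Take $R,M_0,N_0$ from Theorem A with $\varepsilon=1$ and $d=\dim R$ large. Let $M,N$ be the Matlis duals of $M_0,N_0$. The $R$-dual of a minimal free resolution of $M_0$ resolves $M\cong\operatorname{Ext}_R^d(M_0,R)$. So $\operatorname{Tor}_j^R(M,N)$ is Matlis dual to $\operatorname{Tor}_{d-j}^R(M_0,N_0)$, and
$$\chi_{d-1}(M,N)=\ell\operatorname{Tor}_1^R(M_0,N_0)-\ell(M_0\otimes N_0)<0.\tag{10}$$

**Part (1).** For $1\le i\le d-1$, let $X$ be a $(d-1-i)$-th syzygy of $M$. Then $\chi_i(X,N)=\chi_{d-1}(M,N)<0$, so (a) fails.

The elements $x_1,\dots,x_d$ form a regular system of parameters of $R$. For $X'=R/(x_1,\dots,x_i)$ we have $\chi_i(X',N)=\ell\operatorname{Tor}_i^R(X',N)>0$. A suitable direct sum of copies of $X$ and $X'$ therefore has $\chi_i=0$ and $\operatorname{Tor}_i\ne0$ against $N$. So (b) fails.

**Part (2).** Take $d\ge i+3$. The module $X$ above is then torsion-free and nonzero. Lemma 5, applied to $(X,N)$, gives the first assertion.

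Now let $i\ge3$. Choose distinct large prime numbers $a_1,\dots,a_d,a',a''$, and put
$$\mathfrak p=(x_j^{a_j}-x_d^{a'}:j\le i),\qquad\mathfrak q=(x_j^{a_j}-x_1^{a''}:j>i).$$
Since the exponents are large, $\mathfrak pM=0$ and $\mathfrak qN=0$.

Modulo $\mathfrak p+\mathfrak q$ we have $x_1^{a_1a_d}=x_1^{a'a''}$. So $x_1$ is nilpotent there, and hence so is every $x_j$. Thus the $d$ displayed generators form a regular sequence.

Both ideals are prime. For $\mathfrak p$, filter $R$ by giving $x_j$ weight $1/a_j$ for $j\le i$, giving $x_d$ weight $1/a'$, and giving the other parameters weight $1$. The associated graded ring is a polynomial ring over $\mathbb F_p$. The initial forms of the generators of $\mathfrak p$ are the same binomials. They form a regular sequence and, as the exponents are pairwise coprime, they generate the prime ideal of a monomial curve times an affine space. So $R/\mathfrak p$ has a domain as its associated graded ring, and is itself a domain. The argument for $\mathfrak q$ is the same.

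Put $s=d-i-2\ge1$. Let $M'$ be an $s$-th syzygy of $M$ over $R/\mathfrak p$, and let $N'$ be a first syzygy of $N$ over $R/\mathfrak q$. They are torsion-free over these domains. Koszul complexes give
$$\operatorname{Tor}_j^R(R/\mathfrak p,N')=0\quad(j\ge i),\qquad\operatorname{Tor}_j^R(M,R/\mathfrak q)=0\quad(j>d-i).$$
For $j=i$, the first vanishing holds because no nonzero element of $N'$ is killed by $\mathfrak p$.

If $j\ge i$, then $j+s\ge d-2>d-i$. Dimension shifting therefore gives
$$\operatorname{Tor}_j^R(M',N')\cong\operatorname{Tor}_{j+s}^R(M,N')\cong\operatorname{Tor}_{j+s+1}^R(M,N).$$
By (10), $\chi_i(M',N')=\chi_{d-1}(M,N)<0$. Lemma 5, applied to $(M',N')$, gives two prime ideals that meet properly and have $\chi_i<0$. ∎
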